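\documentclass[11pt]{amsart}
\usepackage{amsfonts,amsmath,amsthm}
\usepackage[round]{natbib}

\numberwithin{equation}{section}
\allowdisplaybreaks

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\def\P{\mathbb{P}}
\def\E{\mathbb{E}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\vep}{\varepsilon}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\qi}[1]{\langle #1\rangle}

\begin{document}

\title[The optimal load of parallel joins]
{Subcomplex counts and the optimal load of massively parallel joins}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
\noindent
We consider the evaluation of a fixed join query on $p$ servers, when every relation has at most $N$ tuples and $N$ exceeds a fixed power of $p$. The best possible load per server was known for binary relations, for acyclic queries and for some special families. We determine its exponent for every query. We first use linear programming duality to bound the number of copies of a pattern in any small part of an expanding complex. We then construct such complexes with equally many faces of each prescribed type. It follows that load of order $N/p^{1/\kappa}$ is necessary, where $\kappa$ is the reduced quasi vertex-cover number of the query. The bound holds, in bits, for arbitrary randomized algorithms, and it matches the algorithm of Frisk, Fan and Koutris up to logarithmic factors. Finally, we deduce a lower bound for joins in external memory.
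\end{abstract}

\maketitle

\section{Introduction} \label{s:introduction}

A join is a list of all copies of a small pattern in a large host. The pattern is a hypergraph $G=(V,E)$, whose vertices are called \emph{attributes}. The host has a table $R_e$, called a \emph{relation}, for each hyperedge $e$, with one column for each attribute in $e$. A copy of the pattern is an assignment of values to the attributes whose restriction to every $e$ is a row, or \emph{tuple}, of $R_e$. If $G$ is a triangle, the join lists the triangles of a tripartite graph. In general, the tuples may be regarded as faces of a $|V|$-partite simplicial complex, and the join as the family of copies of one fixed subcomplex.

A large host has to be shared among many machines. In \emph{the massively parallel model} of \cite{BKS17}, there are $p$ servers that exchange messages in a bounded number of rounds, and the cost of an algorithm is its \emph{load}, the largest amount of data that a server receives in a round. The basic problem is to find, for each $G$, the smallest load that suffices for all hosts with at most $N$ tuples in each relation. For one round it was solved by \cite{KBS16}, building on the algorithm of \cite{AU11}. For several rounds, \cite{KBS16} proved a lower bound of order $N/p^{1/\rho}$, where $\rho$ is the fractional edge cover number of $G$. They matched it for several families of patterns and left the general case open.

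The bound $N/p^{1/\rho}$ is now known to be attained, up to logarithmic factors, when all relations are binary (\cite{KST22}) and when $G$ is acyclic (\cite{Hu21,HT24}). It is not the answer in general. For certain patterns in which every attribute lies in two hyperedges, \cite{Hu21} and \cite{HT24} proved a larger lower bound, for algorithms that treat tuples as indivisible. Algorithms for arbitrary patterns were given by \cite{QT21} and \cite{AK25}. Most recently, \cite{FFK26} achieved load $N/p^{1/\kappa}$, up to logarithmic factors, where $\kappa$ is a parameter that they call the reduced quasi vertex-cover of $G$. Whether this load is optimal was left open.

To our knowledge, the existing lower bounds all come from hosts that are Cartesian products, or are obtained from such products by deleting tuples independently at random. These hosts are too restrictive: if $G$ has many overlapping large hyperedges, independent deletion destroys all copies of the pattern. The purpose of this paper is to prove that load $N/p^{1/\kappa}$ is necessary for \emph{every} $G$, once $N$ exceeds a power of $p$ that depends only on $G$. This settles the problem in that range, up to logarithmic factors. The lower bound is our contribution. We also include a short algorithm with load $N/p^{1/\kappa-\vep}$, so that the value of the optimal exponent follows from this paper alone.

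Our starting point is Proposition 3.1 of \cite{SO22}, which extends results of \cite{Alon81}, \cite{FK98} and \cite{JOR04}. It estimates the largest number of copies of a fixed complex in a complex with given numbers of faces by the value of a linear program. A primal solution, which weights the vertices, describes a blow-up with many copies. A dual solution, which weights the faces, gives a matching bound through an inequality of Shearer's type. We use this idea inside a fixed host, where the faces are those that one server can hold. The primal solution then tells an algorithm how to cut the host, and the dual solution limits the fraction of the copies that a server can find. For the two to meet, the host must satisfy a Shearer-type inequality and must have equally many faces of every relevant type. We obtain such hosts as products of very sparse high-dimensional expanders.

Section \ref{sec:basics} defines the model and the parameter $\kappa$. Section \ref{sec:counts} bounds subcomplex counts in hosts whose coordinates are weakly dependent, and Section \ref{sec:complexes} constructs the hosts. The optimal load is determined in Section \ref{sec:load}, and Section \ref{sec:memory} applies the same hosts to external memory.

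\section{The massively parallel model and the join problem} \label{sec:basics}

Throughout, $G=(V,E)$ is a fixed finite hypergraph whose hyperedges are non-empty and cover the non-empty set $V$. We write $[k]=\{1,\ldots,k\}$, and $t_A$ for the restriction of a vector $t$ to a set $A$ of coordinates. An \emph{instance} is a family $R=(R_e)_{e\in E}$ of finite sets $R_e\subseteq\mathbb N^e$. Its \emph{size} is $\max_e|R_e|$, and its \emph{join} is
\[
J(R)=\bigl\{t\in\mathbb N^V:\ t_e\in R_e\ \text{for all } e\in E\bigr\}.
\]
An instance $R'$ is a \emph{subinstance} of $R$ if $R'_e\subseteq R_e$ for all $e$.

For a non-empty $S\subseteq V$, let $E_S$ be the family of inclusion-maximal sets among the traces $e\cap S$, $e\in E$. This is an antichain of non-empty sets. Denote by $\tau(S)$ the value of the linear program
\begin{align} \label{e:primal}
&\min\sum_{v\in S}x_v\\
&\text{subject to}\quad \sum_{v\in e}x_v\ge1,\ e\in E_S,\qquad x_v\ge0,\ v\in S. \notag
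\end{align}
By duality, $\tau(S)$ is also the value of
\begin{align} \label{e:dual}
&\max\sum_{e\in E_S}y_e\\
&\text{subject to}\quad \sum_{e\ni v}y_e\le1,\ v\in S,\qquad y_e\ge0,\ e\in E_S. \notag
\end{align}
The parameter of \cite{FFK26} is
\begin{equation} \label{e:kappa}
\kappa=\kappa(G):=\max_{\emptyset\ne S\subseteq V}\tau(S)\ge1.
\end{equation}

We now describe the model. There are $p$ servers, which know $G$, $N$ and $p$, have unlimited computing power, and share a random string. The input is an instance of size at most $N$, whose entries fit in words of $O(\log N)$ bits. Its tuples are initially placed on the servers in an arbitrary way, at most $\lceil|E|N/p\rceil$ on each. In every round the servers compute and send messages to one another. At the end each server reports a set of vectors, and the run is \emph{successful} if the union of these sets is $J(R)$.

The \emph{load} of a run is the largest number of words received by a server in one round. The \emph{volume} is the largest number of bits received by a server during the whole run. Everything that the server observes, including the senders and the timing of messages, is counted in these bits. For $p\le N$, a run with $O(1)$ rounds and load $L$ has volume $O(L\log N)$.

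An algorithm is \emph{tuple-based} if a server may report $t$ only after it has held all the tuples $t_e$, $e\in E$. Such algorithms lead to a purely extremal quantity. Let $L(N,p)$ be the least $\ell$ such that every instance $R$ of size at most $N$ has subinstances $R^1,\ldots,R^p$ of size at most $\ell$ with
\[
J(R)=J(R^1)\cup\cdots\cup J(R^p).
\]
On a worst-case instance, some server of any tuple-based algorithm must hold at least $L(N,p)$ tuples in the course of the run.

\section{Subcomplex counts under weak dependence} \label{sec:counts}

A host will be described by the law of a random copy of the pattern. Let $S$ be a finite linearly ordered set, and let $X=(X_v)_{v\in S}$ be a random vector on a finite probability space. For $A\subseteq S$, denote by $\Pi_A$ the operator $f\mapsto\E[f\mid X_A]$ on $L^2$. We call $X$ \emph{$\lambda$-decoupled} if
\begin{equation} \label{e:decoupled}
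\bigl\|\Pi_{S_{<v}}\Pi_{A\cup\{v\}}-\Pi_A\bigr\|\le\lambda
\quad\text{for all } v\in S \text{ and } A\subseteq S_{<v},
\end{equation}
where $S_{<v}=\{u\in S:u<v\}$ and $\|\cdot\|$ is the operator norm. In words, given $X_A$, the coordinate $X_v$ is nearly independent of the preceding ones in the spectral sense. A vector with independent coordinates is $0$-decoupled. Conditions of this kind are standard in the theory of high-dimensional expanders; see \cite{DD19} and \cite{GLL22}.

The next proposition provides the dual half of the linear programming argument. For $\lambda=0$ and independent coordinates it is the inequality of \cite{Finner92}, the functional form of Shearer's lemma, and we follow the usual proof of that inequality.

\begin{proposition} \label{prop:count}
Let $X$ be $\lambda$-decoupled, with $\lambda\le1$, and let $\calE$ be a family of non-empty subsets of $S$. Let $y_e\ge0$, $e\in\calE$, be not all zero, with $\sum_{e\ni v}y_e\le1$ for all $v\in S$, and let $\eta$ be the smallest positive $y_e$. Then, for arbitrary sets $A_e$,
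\begin{equation} \label{e:count}
\P\bigl(X_e\in A_e\ \text{for all } e\in\calE\bigr)
\le\prod_{e\in\calE}\P(X_e\in A_e)^{y_e}+|S|\,|\calE|\,\lambda^{\eta}.
\end{equation}
\end{proposition}

\begin{remark} \label{rk:blowup}
Suppose that $\calE=E_S$ and that every event $\{X_e\in A_e\}$ has probability at most $\theta$. An optimal solution of \eqref{e:dual} bounds the main term in \eqref{e:count} by $\theta^{\tau(S)}$. For independent coordinates with small atoms this is the correct order: restrict each $X_v$ to a set of probability about $\theta^{x_v}$, where $(x_v)$ solves \eqref{e:primal}. These are the two halves of Proposition 3.1 in \cite{SO22}, with fractions of faces in place of their numbers.
\end{remark}

\begin{proof}
We may discard the sets $e$ with $y_e=0$ and identify $S$ with $[k]$. Note that $0<y_e\le1$. Let $f_e$ be the indicator of $\{X_e\in A_e\}$, and put
\[
f_{e,j}=\Pi_{e\cap[j]}f_e\in[0,1],\qquad
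Z_j=\E\prod_{e}f_{e,j}^{\,y_e},\qquad j=0,\ldots,k.
\]
Then $Z_k$ is the left-hand side of \eqref{e:count}, and $Z_0$ is the product on the right. It is therefore enough to show that $Z_j\le Z_{j-1}+|\calE|\lambda^\eta$ for $j\in[k]$.

If $j\notin e$, then $f_{e,j}=f_{e,j-1}$ is a function of $X_{[j-1]}$. Since $\sum_{e\ni j}y_e\le1$, H\"older's inequality, applied conditionally on $X_{[j-1]}$, gives
\begin{equation} \label{e:holder}
Z_j\le\E\Bigl[\,\prod_{e\not\ni j}f_{e,j-1}^{\,y_e}\prod_{e\ni j}\bigl(\Pi_{[j-1]}f_{e,j}\bigr)^{y_e}\Bigr].
\end{equation}
For $e\ni j$ and $A=e\cap[j-1]$, the difference
\[
D_e:=\Pi_{[j-1]}f_{e,j}-f_{e,j-1}=\bigl(\Pi_{[j-1]}\Pi_{A\cup\{j\}}-\Pi_A\bigr)f_e
\]
has $L^2$ norm at most $\lambda$, by \eqref{e:decoupled}. All the factors in \eqref{e:holder} lie in $[0,1]$, and $|a^y-b^y|\le|a-b|^y$ for $a,b\ge0$ and $0<y\le1$. Replacing the factors one at a time and using Jensen's inequality, we obtain
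\[
Z_j\le Z_{j-1}+\sum_{e\ni j}\E|D_e|^{y_e}\le Z_{j-1}+\sum_{e\ni j}\lambda^{y_e}\le Z_{j-1}+|\calE|\lambda^\eta. \qedhere
\]
\end{proof}

We will build decoupled vectors by means of two operations.

\begin{lemma} \label{l:product}
{\rm (i)} Let $T\subseteq S$ carry the induced order. If $X_T$ is $\lambda$-decoupled and $X_v$ is constant for $v\notin T$, then $X$ is $\lambda$-decoupled.

{\rm (ii)} If $X^1,\ldots,X^r$ are independent $\lambda$-decoupled vectors indexed by $S$, then the vector with coordinates $X_v=(X_v^1,\ldots,X_v^r)$ is $r\lambda$-decoupled.
\end{lemma}

\begin{proof}
In (i) we have $\Pi_A=\Pi_{A\cap T}$ for all $A$. The operator in \eqref{e:decoupled} thus vanishes if $v\notin T$, and equals the corresponding operator for $X_T$ if $v\in T$.

In (ii) we work on the product space. Each of $\Pi_{S_{<v}}\Pi_{A\cup\{v\}}$ and $\Pi_A$ is a tensor product of $r$ contractions, and corresponding factors differ by at most $\lambda$ in norm. Changing one factor at a time proves the claim.
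\end{proof}

\section{Sparse complexes with equally many faces} \label{sec:complexes}

To make full use of Proposition \ref{prop:count}, we need a decoupled vector whose projections $X_e$, $e\in E_S$, all take about $N$ values. If the coordinates are independent and $X_v$ takes $N^{a_v}$ values, this requires $\sum_{v\in e}a_v=1$ for all $e\in E_S$, and these equations often have no solution. We go to the opposite extreme, and construct a decoupled vector in which any one coordinate carries almost all of the entropy.

Complexes with this property are known from \cite{LSV05} and \cite{KO18}. We can afford degrees that are a small power of the number of vertices, and this allows an elementary construction. The use of low-rank tensors to reach such degrees is due to \cite{Golowich23}.

Let $q$ be a prime and $\qi r=(q^r-1)/(q-1)$. For a function $f$ on the $i$-dimensional subspaces of $\F_q^n$ and an $(i-1)$-dimensional subspace $U'$, let $(\mathsf Tf)(U')$ be the average of $f(U)$ over $U\supset U'$. Norms are taken with respect to uniform probability measures.

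\begin{lemma} \label{l:grassmann}
If $1\le i<n$ and $f$ has mean zero, then $\|\mathsf Tf\|^2\le q^{-1}\|f\|^2$.
\end{lemma}

\begin{proof}
The operator $\mathsf T^*\mathsf T$ describes a step from $U$ to a random hyperplane of $U$, followed by a step to a random $i$-dimensional space containing that hyperplane. Hence
\[
\mathsf T^*\mathsf T=\frac{\Gamma+\qi i I}{\qi i\qi{n-i+1}},
\]
where $\Gamma$ is the adjacency matrix of the Grassmann graph, in which two $i$-dimensional spaces are adjacent if they meet in dimension $i-1$. This graph is regular and connected, and its distinct eigenvalues, in decreasing order, are
\[
q^{r+1}\qi{i-r}\qi{n-i-r}-\qi r,\qquad 0\le r\le\min(i,n-i);
\]
see Theorem 9.3.3 in \cite{BCN89}. Taking $r=1$, the largest eigenvalue of $\mathsf T^*\mathsf T$ on functions of mean zero is
\[
\frac{q\qi{i-1}\qi{n-i}}{\qi i\qi{n-i+1}}\le\frac1q. \qedhere
\]
\end{proof}

Fix integers $m>k\ge1$ and put $D=m(m+1)/2$. Define $\gamma:\F_q^m\to\F_q^D$ by $\gamma(u)=(u_au_b)_{a\le b}$. For a subspace $U\subseteq\F_q^m$, let $W(U)$ be the linear span of $\gamma(U)$. Choose a uniformly random flag $U_1\subset\cdots\subset U_k$ in $\F_q^m$ with $\dim U_j=j$ and, independently, a uniformly random $z\in\F_q^D$. Set
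\begin{equation} \label{e:gadget}
Y_j=\bigl(U_j,\ z+W(U_j)\bigr),\qquad j\in[k].
\end{equation}

\begin{lemma} \label{l:gadget}
{\rm (i)} For each non-empty $A\subseteq[k]$ there is an integer $d(A)$, not depending on $q$, such that $|d(A)-D|\le km$ and $Y_A$ is uniformly distributed on a set of cardinality between $q^{d(A)}$ and $4^kq^{d(A)}$.

{\rm (ii)} The vector $Y$ is $2q^{-1/2}$-decoupled.
\end{lemma}

\begin{proof}
The functions $u\mapsto\xi\cdot\gamma(u)$, $\xi\in\F_q^D$, are the quadratic forms on $\F_q^m$, and $\xi\perp W(U)$ if and only if the form vanishes on $U$. A quadratic form that vanishes at the vectors of a basis and at their pairwise sums is zero, and every quadratic form on $U$ extends to $\F_q^m$. It follows that $\dim W(U_j)=j(j+1)/2$.

Let $A=\{a_1<\cdots<a_r\}$ and $a_0=0$. Since the spaces $W(U_j)$ increase with $j$, specifying $Y_A$ amounts to specifying the partial flag $(U_j)_{j\in A}$ and the coset $z+W(U_{a_1})$. This pair is uniformly distributed. The number of $b$-dimensional subspaces of $\F_q^n$ lies between $q^{b(n-b)}$ and $4q^{b(n-b)}$. So the bounds on the cardinality in (i) hold with
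\[
d(A)=D-\frac{a_1(a_1+1)}2+\sum_{i=1}^r(a_i-a_{i-1})(m-a_i).
\]
The subtracted term and the sum both lie in $[0,km]$, which proves (i).

For (ii), fix $j\in[k]$ and $A\subseteq[j-1]$. The operator in \eqref{e:decoupled} vanishes for $j=1$, so let $j\ge2$. It sends $f$ to $\Pi_{[j-1]}g$, where $g=\Pi_{A\cup\{j\}}f-\Pi_Af$. This $g$ is a function of $Y_{A\cup\{j\}}$, with $\Pi_Ag=0$ and $\|g\|\le\|f\|$. The vector $Y_{[j-1]}$ is measurable with respect to $\calF=\sigma(z,U_1,\ldots,U_{j-1})$, so it suffices to prove that
\begin{equation} \label{e:goal}
\bigl\|\E[g\mid\calF]\bigr\|^2\le\frac4q\,\|g\|^2.
\end{equation}
Given $\calF$, the space $U_j$ is uniform among the $j$-dimensional spaces that contain $U_{j-1}$.

Suppose first that $A\ne\emptyset$, and let $a=\max A$. The coset $z+W(U_j)$ is determined by $Y_a$ and $U_j$, so that $g=g(Y_A,U_j)$. Given $Y_A$, the quotients $U_{j-1}/U_a\subset U_j/U_a$ form a uniformly random nested pair in $\F_q^m/U_a$, and $g(Y_A,\cdot)$ has mean zero. Lemma \ref{l:grassmann}, with $n=m-a$ and $i=j-a$, applies for each value of $Y_A$. Averaging over these values gives \eqref{e:goal}.

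Suppose next that $A=\emptyset$, so that $g$ is a function of $Y_j$ with mean zero. Expand it in the characters $\chi_\xi(z)=\exp(2\pi\sqrt{-1}\,\xi\cdot z/q)$:
\[
g=\sum_{\xi\in\F_q^D}g_\xi(U_j)\chi_\xi(z),\qquad
\E[g\mid\calF]=\sum_{\xi\in\F_q^D}(\mathsf Tg_\xi)(U_{j-1})\chi_\xi(z).
\]
By Parseval's identity, \eqref{e:goal} follows if $\|\mathsf Tg_\xi\|^2\le(4/q)\|g_\xi\|^2$ for every $\xi$. For $\xi=0$ this holds by Lemma \ref{l:grassmann}, because $g_0$ has mean zero.

Let $\xi\ne0$. As $g$ depends on $z$ only through $z+W(U_j)$, we have $g_\xi(U_j)=0$ unless $\xi\perp W(U_j)$. Given $U_{j-1}$, we can generate $U_j$ by adjoining a uniformly random vector $u\notin U_{j-1}$, and $\xi\perp W(U_j)$ implies that $\xi\cdot\gamma(u)=0$. A non-zero polynomial of degree two has at most $2q^{m-1}$ zeros in $\F_q^m$. Therefore
\[
\P\bigl(\xi\perp W(U_j)\mid U_{j-1}\bigr)\le\frac{2q^{m-1}}{q^m-q^{m-1}}\le\frac4q.
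\]
The Cauchy--Schwarz inequality now gives $|\mathsf Tg_\xi|^2\le(4/q)\,\mathsf T(|g_\xi|^2)$ pointwise, and averaging over $U_{j-1}$ completes the proof.
\end{proof}

By Lemma \ref{l:gadget}, all non-empty projections of $Y$ have nearly the same logarithmic size when $m$ is large. If we place $Y$ on the complement of one member of an antichain, it contributes nothing to that member and nearly the same amount to all the others. This gives enough freedom to equalize the exponents exactly.

\begin{proposition} \label{prop:balanced}
Let $\calE$ be a non-empty antichain of non-empty subsets of $S$. There are constants $d,C\ge1$ such that, for every prime $q$, there is a $Cq^{-1/2}$-decoupled vector $X=(X_v)_{v\in S}$ with the following properties. Every projection $X_A$, $A\subseteq S$, is uniform on its support, and
\begin{equation} \label{e:balanced}
q^d\le|{\rm supp}\,X_e|\le Cq^d\quad\text{for all } e\in\calE.
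\end{equation}
\end{proposition}

\begin{proof}
If $\calE=\{e\}$, take independent coordinates that are uniform on $\F_q$, and $d=|e|$. Suppose that $|\calE|\ge2$, and let $m>|S|$.

For $g\in\calE$, let $Y^g$ be the vector \eqref{e:gadget} with $k=|S\setminus g|\ge1$, indexed by $S\setminus g$ in increasing order and extended by constant coordinates on $g$. Let $d_g(\cdot)$ be its exponents from Lemma \ref{l:gadget}. Because $\calE$ is an antichain, $e\setminus g\ne\emptyset$ for distinct $e,g\in\calE$. Define an integer matrix $(a_{eg})_{e,g\in\calE}$ by
\[
a_{ee}=0,\qquad a_{eg}=d_g(e\setminus g)\quad\text{for } e\ne g.
\]
The projection $Y^g_e$ takes between $q^{a_{eg}}$ and $4^{|S|}q^{a_{eg}}$ values, and for $e\ne g$,
\[
\Bigl|\frac{a_{eg}}D-1\Bigr|\le\frac{|S|m}{D}=\frac{2|S|}{m+1}.
\]
As $m\to\infty$, the matrix $(a_{eg}/D)$ thus converges to the matrix with zeros on the diagonal and ones elsewhere. The limit is invertible, and its inverse maps the all-ones vector to the positive vector with entries $1/(|\calE|-1)$. By continuity we may fix $m$ such that $(a_{eg})$ is invertible and its inverse also maps the all-ones vector to a positive vector. That vector is rational. Clearing denominators, we find positive integers $d$ and $n_g$, not depending on $q$, such that
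\begin{equation} \label{e:equalize}
\sum_{g\in\calE}a_{eg}n_g=d\quad\text{for all } e\in\calE.
\end{equation}

Take $n_g$ copies of each $Y^g$, all independent, and combine them into $X$ as in Lemma \ref{l:product}(ii). With $r=\sum_gn_g$, the vector $X$ is $2rq^{-1/2}$-decoupled, by Lemmas \ref{l:product} and \ref{l:gadget}. Each $X_A$ is uniform on the product of the supports of its components. Hence \eqref{e:equalize} gives \eqref{e:balanced} with $C=4^{|S|r}\ge2r$.
\end{proof}

The following theorem is the source of all our lower bounds.

\begin{theorem} \label{t:host}
There are constants $0<c_0\le1$ and $K\ge3$, depending only on $G$, with the following property. For all integers $p\ge1$ and $N\ge Kp^K$, there are an instance $R$ of size at most $N$, with entries in $[N]$, and a non-empty set $\Omega\subseteq J(R)$, such that
\begin{equation} \label{e:host}
|J(R')\cap\Omega|\le\frac{|\Omega|}{4p}
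\end{equation}
for every subinstance $R'$ of size at most $c_0Np^{-1/\kappa}$.
\end{theorem}

\begin{remark} \label{rk:example}
Here is a pattern for which independent deletion from a product cannot replace our construction. Let $V$ be the union of two disjoint sets $V_1,V_2$ of six attributes each. Let $E$ consist of all pairs that meet both sets, and all triples inside either set. Then $\rho=4$ and $\kappa=6$. Suppose that attribute $v$ has $N^{a_v}$ values, and that tuples are kept independently so that each relation has at most $N$ of them in expectation. If the pair relations are to have about $N$ tuples, the mean $\bar a$ of the $a_v$ over one of the two sets must be at least $1/2$. The expected number of assignments to that set satisfying its $20$ triple relations is then at most $N^{6\bar a+20(1-3\bar a)}\le N^{-7}$. So the join is empty with high probability.
\end{remark}

\begin{proof}
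Choose $S$ with $\tau(S)=\kappa$ and an optimal solution $(y_e)$ of \eqref{e:dual}. Let $\eta$ be its smallest positive entry, and let $d,C$ be the constants of Proposition \ref{prop:balanced} for $\calE=E_S$. If $K$ is large, Bertrand's postulate provides a prime $q$ with
\[
\tfrac12(N/C)^{1/d}\le q\le(N/C)^{1/d}.
\]
Increasing $K$, we may also assume that $N\ge Kp^K$ implies
\begin{equation} \label{e:error}
Cq^{-1/2}\le1\quad\text{and}\quad|S|\,|E_S|\,(Cq^{-1/2})^\eta\le\frac1{8p}.
\end{equation}

Let $X$ be the vector of Proposition \ref{prop:balanced}, extended by constant coordinates on $V\setminus S$. Put $\Omega={\rm supp}\,X$ and $R_e={\rm supp}\,X_e$ for $e\in E$. Clearly $\Omega\subseteq J(R)$. Every trace $e\cap S$ is contained in a member of $E_S$, so $|R_e|\le Cq^d\le N$. In particular each attribute takes at most $N$ values, which we relabel by elements of $[N]$.

Let $R'$ be a subinstance of size at most $\ell$. For each $g\in E_S$, choose $e\in E$ with $e\cap S=g$. The event $\{X_e\in R'_e\}$ depends only on $X_g$, and by \eqref{e:balanced} its probability is at most $\ell q^{-d}$. Since $X$ is uniform on $\Omega$ and $\sum_gy_g=\kappa$, Proposition \ref{prop:count} and \eqref{e:error} yield
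\[
\frac{|J(R')\cap\Omega|}{|\Omega|}\le\Bigl(\frac{\ell}{q^d}\Bigr)^{\kappa}+\frac1{8p}
\le\Bigl(\frac{2^dC\ell}{N}\Bigr)^{\kappa}+\frac1{8p}.
\]
For $c_0=2^{-d-3}/C$ and $\ell\le c_0Np^{-1/\kappa}$, the first term is at most $8^{-\kappa}/p\le1/(8p)$.
\end{proof}

\section{The optimal load} \label{sec:load}

We can now state our main result.

\begin{theorem} \label{t:main}
For every hypergraph $G$ there are constants $c>0$ and $K\ge3$ such that the following hold for all integers $p\ge1$ and $N\ge Kp^K$.

{\rm (i)} We have $L(N,p)\ge cNp^{-1/\kappa}$.

{\rm (ii)} Consider any algorithm, with any number of rounds. Suppose that on every instance of size at most $N$, and for every initial placement, its run is successful and has volume at most $B$ with probability at least $1/2$. Then
\begin{equation} \label{e:bits}
B\ge cNp^{-1/\kappa}-(|E|+6)N/p.
\end{equation}

{\rm (iii)} For every $\vep>0$ there is a deterministic algorithm with $O(1)$ rounds and load $O(Np^{-1/\kappa+\vep})$. Moreover, $L(N,p)=O(Np^{-1/\kappa+\vep})$. The implied constants depend only on $G$ and $\vep$.
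\end{theorem}

\begin{remark} \label{rk:main}
Part (i) is the lower bound for tuple-based algorithms, while part (ii) places no restriction on the encoding of messages. If $\kappa>1$, the subtracted term in \eqref{e:bits} is negligible for large $p$. If $\kappa=1$, then $Np^{-1/\kappa}$ is just the order of the initial share of a server. Thus the optimal exponent of $p$ is $-1/\kappa$ for every $G$. Part (iii) is a weaker form of the theorem of \cite{FFK26}, who have logarithmic factors in place of $p^\vep$. We do not use their theorem, but together with (i) and (ii) it determines the optimal load up to such factors.
\end{remark}

\begin{remark} \label{rk:range}
Some assumption of the form $N\ge p^K$ is unavoidable. A join has at most $N^\rho$ elements (\cite{AGM13}), so $L(N,p)=1$ for $p\ge N^\rho$, and (i) cannot hold for all $p$ when $\kappa>\rho$. We have not tried to optimize $K$, and we do not determine the load when $p$ is a larger power of $N$.
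\end{remark}

\begin{proof}
Let $c_0$, $K$, $R$ and $\Omega$ be as in Theorem \ref{t:host}. Put $\ell=c_0Np^{-1/\kappa}$, $\delta=1/(16|E|)$ and $c=\delta c_0$. By \eqref{e:host}, the joins of $p$ subinstances of size at most $\ell$ cover at most a quarter of $\Omega$. This proves (i).

For (ii) we pass to a random subinstance, in the spirit of \cite{KBS16}. Assign the tuples of $R$ to the servers in advance, at most $n_0=\lceil|E|N/p\rceil$ to each. Delete every tuple independently with probability $\delta$, and run the algorithm on the remaining instance $\widetilde R$ with this placement. An element of $\Omega$ fails to lie in $J(\widetilde R)$ with probability at most $|E|\delta=1/16$. By Markov's inequality,
\begin{equation} \label{e:survive}
\P\bigl(|J(\widetilde R)\cap\Omega|\ge|\Omega|/2\bigr)\ge7/8.
\end{equation}
By averaging, we can fix the random string so that, with probability at least $1/2$ over $\widetilde R$, the run is successful and has volume at most $B$.

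A \emph{view} consists of the name of a server, the set of its initial tuples, and a received string of at most $B$ bits. There are at most $p\,2^{n_0+B+1}$ views. A view $w$ determines the report of its server. Let $O^w$ be the part of this report that lies in $\Omega$, and let $R^w$ be the subinstance of $R$ formed by the projections of $O^w$ to the hyperedges. Call $w$ \emph{large} if $R^w$ has size greater than $\ell$. For a fixed large view, the probability that $R^w$ is a subinstance of $\widetilde R$ is at most $e^{-\delta\ell}$.

Suppose that $p\,2^{n_0+B+1}e^{-\delta\ell}\le1/8$. Then, with probability at least $1/2-1/8-1/8$, the run is successful with volume at most $B$, the event in \eqref{e:survive} occurs, and no large view $w$ has $R^w$ contained in $\widetilde R$. In a successful run all reported vectors lie in $J(\widetilde R)$, so $R^w$ is contained in $\widetilde R$ for each of the $p$ views that actually occur. None of these views is therefore large. Since $O^w\subseteq J(R^w)\cap\Omega$, it follows from \eqref{e:host} that the servers report at most $|\Omega|/4$ elements of $\Omega$. This contradicts success. We conclude that
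\[
B+n_0+4+\log_2p\ge\delta\ell.
\]
As $N/p\ge p$, we have $n_0+4+\log_2p\le(|E|+6)N/p$, and \eqref{e:bits} follows.

It remains to prove (iii). Here we use the primal program \eqref{e:primal} to cut the instance, as in \cite{AU11} and \cite{FFK26}. Let $r\ge2$ be an integer, and put
\[
h=r+|V|,\qquad\Delta=\lfloor p^{1/h}\rfloor,\qquad s=\bigl(\Delta/(6|E|)^{|V|}\bigr)^{1/\kappa}.
\]
If $s<1$, then $p$ is bounded and one server can receive the whole input. So assume that $s\ge1$, and note that $s\le\Delta$.

A \emph{piece} consists of a set $S\subseteq V$ of free attributes, fixed values for the other attributes, and relations on the free attributes. Initially there is one piece, with $S=V$. We describe a \emph{stage}, which is applied to a piece of size at most $M$ with $S\ne\emptyset$. A piece with $S=\emptyset$ represents at most one vector and is left unchanged.

First keep one relation for each $g\in E_S$. Delete from it every tuple whose projection is missing from some relation with attribute set contained in $g$, and then discard the other relations. This changes neither the join nor the bound $M$.

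Next let $(x_v)$ be an optimal solution of \eqref{e:primal}, and put $\sigma_v=\lceil s^{x_v}\rceil\le2s^{x_v}$. For each $v\in S$ in turn, split every current part along $v$ as follows. Sort each of its non-empty relations $Q$ involving $v$ by the value of $v$, and mark the values in positions $\lceil i|Q|/\sigma_v\rceil$, $i\in[\sigma_v]$. The marked values and the gaps between them partition $\mathbb N$ into at most $3|E|\sigma_v$ classes. A gap contains the values of at most $|Q|/\sigma_v$ tuples of $Q$. Form one new part for each class, by restricting $v$ to that class.

At the end of the stage there are at most
\[
\prod_{v\in S}6|E|s^{x_v}\le(6|E|)^{|V|}s^{\kappa}=\Delta
\]
parts. They are the new pieces, and their joins partition the old join. If a part was restricted to a marked value of some $v$, we declare $v$ fixed. If it was restricted to gaps only, then its relation on $g\in E_S$ has at most $M/\prod_{v\in g}\sigma_v\le M/s$ tuples, by the constraint in \eqref{e:primal}.

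Along any branch, at most $|V|$ stages fix an attribute. After $j$ stages there are thus at most $\Delta^j$ pieces, each of size at most $\max(1,Ns^{|V|-j})$. For $j=h$ we obtain at most $p$ pieces of size at most $Ns^{-r}$, since $Ns^{-r}\ge N/p\ge1$. The projection of the join of a piece to any $e\in E$ has no more elements than the size of the piece. Hence $L(N,p)\le Ns^{-r}$.

To run this procedure in parallel, give each piece present after $j$ stages its own group of $\Delta^{h-j}$ servers. A set of $T$ items spread evenly over $P$ servers can be sorted and ranked deterministically in $O(1)$ rounds with load $O(T/P+P^2)$; see \cite{Goodrich99}. The deletions are done by sorting two relations together on their common attributes, after which every server announces its last key and whether that key occurs in the relation with fewer attributes. The splits are done by sorting and by broadcasting the $O(\Delta)$ marked values. One more sort distributes the new pieces among their groups. Each tuple is copied at most $\Delta$ times in a stage. So for $j<h$, stage $j+1$ takes $O(1)$ rounds and has load
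\[
O\bigl(Ns^{|V|-j}\Delta^{j+1-h}+p^2\bigr)=O\bigl(Ns^{1-r}\bigr),
\]
where we used $s\le\Delta$ and $Ns^{1-r}\ge N/p\ge p^2$. After $h$ stages each piece is held by one server, which reports its join. Finally,
\[
Ns^{1-r}=O\Bigl(Np^{-\frac{r-1}{\kappa(r+|V|)}}\Bigr),
\]
and (iii) follows by taking $r$ large.
\end{proof}

\section{Joins in external memory} \label{sec:memory}

Theorem \ref{t:host} also applies to a single machine whose input is stored on a disk. The memory holds $M$ tuples, and one transfer moves at most $b\le M$ tuples between the disk and the memory. A vector $t$ may be reported only while all the tuples $t_e$ are in memory. The classical lower bound on the number of transfers, which comes from product instances, has order $(N/M)^\rho M/b$. When the memory is large, $\rho$ can be replaced by $\kappa$.

\begin{theorem} \label{t:memory}
For every $G$ there are $c_1,\beta>0$ with the following property. If $N$ is large and $N^{1-\beta}\le M\le c_1N$, then on some instance of size at most $N$ every algorithm makes at least $c_1(N/M)^\kappa M/b$ transfers.
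\end{theorem}

\begin{proof}
Let $c_0$ and $K$ be as in Theorem \ref{t:host}, and put
\[
c_1=\tfrac12(c_0/2)^\kappa,\qquad\beta=\frac1{2K\kappa},\qquad
p=\Bigl\lfloor\Bigl(\frac{c_0N}{2M}\Bigr)^\kappa\Bigr\rfloor\ge1.
\]
Then $p^K\le N^{1/2}$, so Theorem \ref{t:host} provides $R$ and $\Omega$ once $N\ge K^2$. Following \cite{HK81}, divide a run on $R$ into periods of $\lfloor M/b\rfloor$ transfers, the last of which may be shorter. At most $2M\le c_0Np^{-1/\kappa}$ tuples are in memory in the course of one period. By \eqref{e:host}, at most $|\Omega|/(4p)$ elements of $\Omega$ are reported in it. There are consequently at least $4p$ periods, and the number of transfers is at least
\[
(4p-1)\lfloor M/b\rfloor\ge pM/b\ge c_1(N/M)^\kappa M/b. \qedhere
\]
\end{proof}

\end{document}
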